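\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\om}{\omega}
\newcommand{\ddc}{dd^c}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\bmu}{\boldsymbol\mu}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Kähler cone manifolds]{Kähler cone manifolds, quotient singularities and the polyhedral Frankel conjecture}
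\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kähler cone manifolds are normal complex spaces, and that they have only quotient singularities when the cone angles are less than $2\pi$. The compact ones are then exactly the klt pairs with a Kähler-Einstein metric of constant holomorphic sectional curvature. Those which are positively curved, or flat with irreducible reflection holonomy, are finite quotients of weighted projective spaces. This settles Panov's polyhedral version of the Frankel conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

There are two ways of saying that a Kähler-Einstein metric has conic singularities. In the first, one starts from a complex space. Given a klt pair $(X,\Delta)$, where $\Delta=\sum(1-\beta_k)D_k$ and $\beta_k\in(0,1)$, one considers closed positive currents with bounded potentials such that
\[\Ric\om=\mu\,\om+[\Delta].\]
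On a projective manifold with a normal crossing divisor, such a current is locally quasi-isometric to a product of flat cones. This was proved in \cite{CGP,GP} for simple normal crossings, and by Guenancia \cite{Gue} when the components may cross themselves.

In the second, due to Thurston \cite{Thu}, one starts from a metric space. A \emph{Kähler cone manifold} of curvature $\kappa=-1,0,1$ is locally isometric to the ball, to $\C^n$ or to $\P^n$ outside a singular set, and is an exact cone near each of its points (Definition \ref{def:cone}). No complex structure is given along the singular set, and the strata may meet in any way. Thurston's moduli spaces of flat spheres are examples, and so are the polyhedral Kähler manifolds of Panov \cite{Pan}.

Do the two notions agree when the holomorphic sectional curvature is constant, and which complex spaces occur?

\medskip

Panov \cite{Pan} extended the complex structure of polyhedral Kähler manifolds over the singular set in complex dimension two. In higher dimension, de Borbon and Panov \cite{dBP} classified the polyhedral Kähler metrics on $\P^n$ with angles less than $2\pi$ along a hyperplane arrangement. They assume from the outset that the space is a complex manifold, and point out the extension problem in \cite[\S2.1]{dBP}. In the opposite direction, they pass from flat connections to polyhedral metrics for divisors which are locally arrangements, and de Borbon \cite{dB} describes constant curvature metrics near a smooth divisor. As for the underlying space, Cheeger \cite{Che} showed that a polyhedral space with angles at most $2\pi$ is a real homology manifold. We prove:

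\begin{mthm}
Let $(X,\om)$ be a Kähler cone manifold of dimension $n$ and curvature $\kappa$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The complex structure extends to make $X$ a normal complex space, in which the singular set of the metric is analytic.
\end{enumerate}
Assume moreover that the cone angles $2\pi\beta_k$ along the divisorial components $D_k$ of this set are less than $2\pi$, and put $\Delta=\sum(1-\beta_k)D_k$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,start=2]
\item $X$ has only quotient singularities, $(X,\Delta)$ is klt, and $\om$ is a Kähler-Einstein metric for this pair. If $X$ is compact and $\kappa\ne0$, then $X$ is projective.
\item Let $X$ be compact. Suppose that $\kappa=1$, or that $\kappa=0$ and the holonomies of the loops around the $D_k$ generate a nontrivial irreducible subgroup of $U(n)$. Then $X$ is the quotient of a weighted projective space by a finite group acting freely in codimension one.
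\end{enumerate}
Conversely, a Kähler-Einstein metric of constant holomorphic sectional curvature on a compact Kähler klt pair $(X,\Delta)$ makes $X$, after scaling, a Kähler cone manifold with angles less than $2\pi$. In particular, $X$ then has only quotient singularities.
\end{mthm}

So the theorem is a regularity statement for the space as well as for the metric. It concerns constant holomorphic sectional curvature only, but it allows arbitrary real angles and assumes nothing about how the divisors meet. It has the following consequence, conjectured in \cite{Pan} as the analogue of the theorem of Mori \cite{Mor} and Siu--Yau \cite{SY}.

\begin{mcor}
Let $X$ be a closed connected PL manifold with a piecewise Euclidean metric whose cone angles are at most $2\pi$. If its holonomy is irreducible and $b_2(X)>0$, then $X$ has a complex structure, parallel on the regular part, for which it is biholomorphic to $\P^n$.
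\end{mcor}

Part (ii) is also a complex analytic counterpart of Petrunin's problem of smoothing nonnegatively curved polyhedral spaces into orbifolds. See \cite{LMPS} for real dimension three; a Ricci flow approach in general has been announced by Bamler and Cabezas-Rivas. No flow is used here.

\medskip

Let us describe the main difficulty. By induction, a tangent cone of $X$ is a cone over a projective orbifold whose tangent bundle has a positively curved singular metric, and one would like to apply Mori's theory to it. But the metric says nothing directly about the curves lying in its singular set. Indeed, the tangent bundle of the blow-up of $\P^2$ has a semipositive singular metric and is not nef. We show that the loss of positivity along such a curve is at most a Lelong number times the negativity of the tangent bundle \emph{itself}. For a Kähler metric with bounded potentials this Lelong number is less than $1$, so the loss can be absorbed. The proof has four steps:

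\begin{enumerate}[label=\textit{Step \arabic*.},leftmargin=*]
\item Show that the tangent cones are affine varieties, using a $\C^*$-action.
\item Identify cone manifolds with weak metrics of constant curvature, by a local argument.
\item Prove that the tangent bundle is positive along every curve.
\item Deform minimal orbifold rational curves to obtain a weighted projective space.
\end{enumerate}

Finally, in \S\ref{sec:ex} we apply the theorem to reflection groups. This gives a proof without classification of the Bernstein--Schwarzman conjecture, which Rains \cite{Rai} established case by case.

\section{Cone manifolds vs complex spaces}

The simplest example is the plane cone of angle $2\pi\beta$. Its flat coordinate $\zeta$ is multivalued, while $z=\zeta^{1/\beta}$ is a holomorphic coordinate at the apex. In dimension two, compare the quotients of $\C^2$ by $\{\pm1\}$ and by the reflection group $\mathfrak S_3$. The first is a singular complex space, although its metric is smooth outside the apex. The second is a complex manifold, although its metric has angle $\pi$ along a cuspidal curve.

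We write $\ddc=\frac i\pi\partial\bar\partial$ and
\[\phi_0(r)=\tfrac12r^2,\qquad\phi_{\pm1}(r)=\pm\tfrac12\log(1\pm r^2).\]
Thus $\ddc\phi_\kappa(|\zeta|)$ is the metric of the complex space form $M_\kappa$ in an affine chart. Its Einstein constant is $(n+1)\kappa$. Lengths are normalized so that $\kappa=0$ gives the Euclidean metric.

\begin{defi}\label{def:cone}
A \emph{flat Kähler cone} of dimension $0$ is a point. In dimension $n\ge1$, it is the metric cone $C$ over a compact connected length space, together with a complex structure on its locally Euclidean part $C^\circ$. We require every point other than the apex $o$ to have a neighborhood isomorphic to a neighborhood of the apex in $\C\times C'$, where $C'$ is a flat Kähler cone of dimension $n-1$. We denote by $r$ the distance to $o$.

A \emph{Kähler cone manifold} of curvature $\kappa$ is a connected length space $X$, with a complex structure on its Riemannian part $X^\circ$, in which every point has a neighborhood isomorphic to a neighborhood of the apex in a flat Kähler cone endowed with the metric $\ddc\phi_\kappa(r)$.
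\end{defi}

Here an isomorphism is a pointed isometry which is holomorphic on the regular part. The manifold $C^\circ$ is connected and dense. It has multivalued flat coordinates $\zeta$ with unitary monodromy, and $r=|\zeta|$. The definition has the following immediate consequence.

\begin{enumerate}[label=$(*)$,leftmargin=*]
\item Let $W$ be a nonempty subset of a flat Kähler cone manifold. Choose $x\in W$ and a local model $\C^k\times C'$ at $x$ with $k$ as large as possible. Then $W\subset\C^k\times\{o\}$ near $x$.
\end{enumerate}

Thurston and Panov use a real induction instead, in which the factor split off is $\R$. The next lemma shows that their spaces are covered, provided the strata of real codimension two are complex; compare \cite{Pan,McM}. This proviso is part of Panov's definition. It is automatic when the angle is not a multiple of $2\pi$, because the stratum is then the fixed space of a unitary map.

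\begin{lemm}\label{lem:real}
Let $C$ be a Euclidean cone manifold in the sense of \cite{Thu} which is a cone. Suppose that $C^\circ$ has a parallel orthogonal complex structure $J$ for which the singular strata of real codimension two are complex. Then $C$ is a flat Kähler cone.
\end{lemm}

\begin{proof}
The tangent cone at a point other than the apex is a product $\R\times C''$. Let $e$ be the unit vector field along $\R$. It is tangent to the strata of codimension two, hence so is the parallel field $Je$. A trajectory of $Je$ can therefore leave the regular part only through a stratum of codimension at least three. The trajectories which do so lie in countably many flat pieces of codimension at least two, and removing them does not change distances. So the flow of $Je$ extends to isometries of $C''$.

This flow moves the apex along a line. Hence $C''$ is its own tangent cone at the other points of that line, and it splits as $\R\times C'$ with $\R$ tangent to $Je$. The cone $C'$ satisfies the hypotheses of the lemma, and we conclude by induction.
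\end{proof}

Part (i) of the Main Theorem is local, and follows from the next statement. The angles are arbitrary.

\begin{prop}\label{prop:affine}
A flat Kähler cone $C$ is a normal affine variety, whose holomorphic functions are the continuous functions that are holomorphic on $C^\circ$. The set $C\setminus C^\circ$ is algebraic. Moreover:
\begin{enumerate}[label=$\alph*.$,leftmargin=*]
\item There is an effective $\C^*$-action, given in flat coordinates by $\zeta\mapsto\tau^\Lambda\zeta$, where $\Lambda$ is a parallel positive definite Hermitian endomorphism of $TC^\circ$.
\item Define $N$ by $N=1$ on $\{r=1\}$ and $N(\tau x)=|\tau|N(x)$. Then $\log N$ is continuous and psh on $C\setminus\{o\}$, and $\ddc\log N$ represents an ample class on $Y=(C\setminus\{o\})/\C^*$.
\end{enumerate}
\end{prop}

We will use two criteria. A line bundle on a compact complex manifold is big if it has a singular metric of semipositive curvature which is smooth and positive on a nonempty open set \cite[Theorem 1.3]{Pop}. A line bundle $L$ on a Moishezon space is ample if $L^{\dim Z}\cdot Z>0$ for every irreducible subvariety $Z$ \cite[Theorem 3.11]{Kol}.

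\begin{proof}
By induction on the dimension, $C^*=C\setminus\{o\}$ is a normal complex space in which $C^*\setminus C^\circ$ is analytic. The dilations are automorphisms of $C^*$. So the Euler field $\sum\zeta_j\partial/\partial\zeta_j$ is holomorphic on $C^*$ and tangent to $C^*\setminus C^\circ$. Any holomorphic vector field commuting with the dilations is complete, since it descends to the compact space $C^*/2^{\mathbb Z}$.

We thus obtain a flow of holomorphic isometries $\zeta\mapsto e^{it}\zeta$. Its closure in the isometry group is a compact torus $T$. The elements of the Lie algebra of $T$ are holomorphic Killing fields commuting with the dilations, so they have the form $i\Lambda\zeta$ with $\Lambda$ parallel and Hermitian. As $\Lambda=\mathrm{Id}$ occurs, some circle in $T$ has $\Lambda>0$. Its complexification is the action in $a$. If $\lambda$ and $\lambda'$ are the smallest and largest eigenvalues of $\Lambda$, then
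\[\tau^{\lambda}r(x)\le r(\tau x)\le\tau^{\lambda'}r(x)\qquad(\tau\ge1).\]
Hence the action on $C^*$ is proper, $N$ is well defined and continuous, and $Y$ is a compact normal complex space. If $q$ is a common multiple of the orders of the stabilizers, $C^*/\bmu_q$ is the complement of the zero section in a line bundle $L^{-1}$ over $Y$, and $N^q$ is a Hermitian norm on it.

On $C^\circ$, the hypersurface $\{N=1\}=\{r^2=1\}$ is strictly pseudoconvex. So $\ddc\log N$ is semipositive there, and positive transversally to the orbits. By continuity $\log N$ is psh on $C^*$. The first criterion, applied on a resolution, shows that $L$ is big. Thus $Y$ is Moishezon.

Let $Z\subset Y$ be irreducible, with preimage $W\subset C^*$. Apply $(*)$ to $W_{\rm reg}\cap\{r=1\}$. This is a topological hypersurface of $W_{\rm reg}$, so $W$ itself lies in $\C^k\times\{o\}$ near the point $x$ obtained. The function $r^2$ differs from the squared distance to $x$ by a continuous function which is pluriharmonic on $C^\circ$. By normality this difference and its opposite are psh. Hence $r^2$ is smooth and strictly psh on $\C^k\times\{o\}$. As before, the curvature of $L$ is then smooth and positive on an open subset of $Z$. Since the weights are continuous and psh, $L^{\dim Z}\cdot Z>0$. So $L$ is ample.

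The sheaves of homogeneous functions on $C^*$ are coherent on $Y$, hence algebraic. Therefore $C^*$ is a finite algebraic cover of the punctured affine cone of $(Y,L)$. The normalization of that cone in $C^*$ adds a single point, at the end $N\to0$, and is thus homeomorphic to $C$. The set $C^*\setminus C^\circ$ is $\C^*$-invariant, so it is algebraic. The description of the holomorphic functions is Riemann's extension theorem.
\end{proof}

The same induction shows that, outside an analytic subset of codimension at least two, $C$ is locally the product of $\C^{n-1}$ with a plane cone.

\section{Weak metrics of constant holomorphic sectional curvature}

\subsection{Notion of weak Kähler metric}

Let $U$ be a normal complex space. By a \emph{weak Kähler metric} we mean a closed positive $(1,1)$-current $\om$ which has locally bounded psh potentials, locally dominates a smooth Kähler form, and is a smooth Kähler metric on the complement $U^\circ\subset U_{\rm reg}$ of a nowhere dense analytic subset. The conic metrics of \cite{Gue} are examples.

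Their key property for us is the following.

\begin{lemm}\label{lem:lelong}
Let $\om$ be a weak Kähler metric near $0\in\C^n$, and let $\sigma\ne0$ be a $(1,0)$-form with constant coefficients. Then $|\sigma|_\om$ is bounded near $0$, but is not $O(|z|)$.
\end{lemm}

\begin{proof}
Boundedness holds because $\om$ dominates a smooth metric. If $|\sigma|_\om\le A|z|$, then $\om\ge c|z|^{-2}i\sigma\wedge\bar\sigma$ on $U^\circ$ for some $c>0$. So $\om$ has infinite mass near $0$ on a general line through $0$. This is impossible, since its potential restricts to a bounded subharmonic function on that line.
\end{proof}

\subsection{Previous results}

Kähler-Einstein metrics on klt pairs were constructed in \cite{EGZ,BBEGZ}. They have bounded potentials and are smooth on $X_{\rm reg}\setminus\operatorname{Supp}\Delta$. Their strict positivity is due to Chen, Chiu, Hallgren, Székelyhidi, Tô and Tong.

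\begin{theo}[{\cite[Theorems 1.1 and 1.2]{CCHSTT}}]\label{thm:current}
A Kähler-Einstein metric on a compact Kähler klt pair with effective boundary dominates a smooth Kähler form. It is therefore a weak Kähler metric.
\end{theo}

We also need Cheeger's Bochner theorem. It applies to compact flat Kähler cone manifolds with angles less than $2\pi$, because a compact length space which is a Euclidean cone near each point has a triangulation by Euclidean simplices \cite{LP}.

\begin{theo}[\cite{Che}]\label{thm:cheeger}
Let $X$ be a closed normal pseudomanifold with a piecewise Euclidean metric whose cone angles are at most $2\pi$. Then $b_p(X)$ is at most the dimension of the space of parallel $p$-forms on the regular part.
\end{theo}

\subsection{From weak metrics to cone manifolds}

The following equivalence is local in the analytic topology.

\begin{prop}\label{prop:weak}
A Kähler cone manifold with angles less than $2\pi$ is the same thing as a connected normal complex space $U$ with a weak Kähler metric $\om$ such that $(U^\circ,\om)$ is locally isomorphic to $M_\kappa$. This class is stable under finite connected normal covers which are étale in codimension one.
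\end{prop}

\begin{proof}
Start from a cone manifold, with local model $C$. The potential $\phi_\kappa(r)$ is continuous, and near $o$ the metric is comparable to the flat one. For a holomorphic function $g$, the function $\log|dg|$, computed with the flat metric, is psh on $C^\circ$. Since $\beta_k<1$, it is locally bounded above wherever $C$ is the product of $\C^{n-1}$ with a plane cone. Psh functions on a normal space extend across analytic sets of codimension two, so $|dg|$ is locally bounded everywhere. Taking for $g$ the coordinates of a local embedding shows that $\om$ dominates a smooth Kähler form. This argument applies equally on a cover which is étale in codimension one. So it remains to prove the converse.

Fix $x\in U$, a bounded potential $u$ near $x$, and a resolution $\pi$ on which the complement of $U^\circ$ becomes a normal crossing divisor. Let $F$ be the multivalued developing map from $U^\circ$ to $M_\kappa$.

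\smallskip
\emph{The developing map has limits.} We use Calabi's embedding \cite{Cal}. Expanding $e^{2\phi_\kappa(|\zeta|)}$ as a sum of squared moduli of monomials gives a holomorphic isometric embedding of $M_\kappa$ in the projective space of a Hilbert space. The distance between two image points is a continuous strictly increasing function of their distance in $M_\kappa$.

Take a polydisc centered at a point $y$ of the resolution, in which the divisor is $z_1\cdots z_k=0$. On the universal cover of its complement, $F$ has a holomorphic lift $\widetilde F$ to the Hilbert space with $\log\|\widetilde F\|=u\circ\pi$. The deck transformations preserve $\|\widetilde F\|$. By polarization they act on the closed span of its values by commuting unitary operators $e^{2\pi iA_1},\dots,e^{2\pi iA_k}$, where the spectral measure of each $A_j$ is carried by $[0,1)$. So $\widetilde F=z^Af$ with $f$ single-valued.

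If $f_m$ are the Laurent coefficients of $f$ in $z_1,\dots,z_k$, the mean of $\|\widetilde F\|^2$ over a torus is $\sum_m\||z|^{A+m}f_m\|^2$. It is bounded, so $f_m=0$ whenever some $m_j$ is negative, and $f$ is holomorphic on the polydisc. As $z\to0$ with bounded arguments, $\widetilde F$ therefore tends to the projection of $f(0)$ on $\bigcap\ker A_j$. This limit is nonzero because $u$ is bounded below.

Thus $F$ has a limit at $y$, fixed by the local monodromy. In an affine chart centered at this limit, the monodromy is unitary and can be diagonalized. We get
\begin{equation}\label{eq:normal}
F=(z^{a_1}f_1,\dots,z^{a_n}f_n),\qquad a_j\in[0,1)^k,\quad f_j\text{ holomorphic},\quad F(y)=0.
\end{equation}
In particular $|F|$ is continuous, and its zero set is analytic.

\smallskip
\emph{The radial function.} The psh functions $\phi_\kappa(|F|)$ and $u\circ\pi$ are bounded and have the same $\ddc$ off the divisor. So they differ by a pluriharmonic function on the whole polydisc. By \eqref{eq:normal}, $F$ restricts to a multivalued holomorphic map at the general point of any curve. If the curve lies in a fiber of $\pi$, then $\phi_\kappa(|F|)$ is harmonic on it, so $F$ is constant on it.

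It follows that $F$ vanishes along the fiber near $y$. The germs of $|F|$ and of the pulled back Euler field, which do not depend on the choice of centered chart, therefore glue along $\pi^{-1}(x)$. They descend to a continuous function $r$ near $x$ and to a holomorphic vector field $\xi$ on $U^\circ$ near $x$. We have $\om=\ddc\phi_\kappa(r)$.

On a curve in $\{F=0\}$ the function $u\circ\pi$ is harmonic. Since $\om$ dominates a smooth Kähler form, such a curve is contracted by $\pi$. Hence $x$ is an isolated zero of $r$.

\smallskip
\emph{The cone structure.} Replace $\om$ by the flat metric $\ddc\phi_0(r)$, which is comparable to it. The field $\xi$ is bounded for a smooth metric, so it extends holomorphically. A trajectory starting in $U^\circ$ leaves $U^\circ$ only at isolated times. Hence the backward flow multiplies $r$ by $e^{-t}$, and it contracts a neighborhood $\{r<\varepsilon\}$ to $x$ by homotheties. On the invariant open set where $\om$ is a smooth metric, it is thus a Riemannian cone.

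By \eqref{eq:normal}, $\pi^*\om$ is bounded above by a product of plane cones of small angles, so the distance extends continuously to the resolution. By scaling, the diameter of $\{r<\varepsilon\}$ tends to $0$ with $\varepsilon$. This holds at each point of $U$, and the distance dominates a smooth one. So it is a distance on $U$ inducing the topology, and near $x$ it is the cone over a compact connected space.

Let $x'\ne x$ be close to $x$, with Euler field $\xi'$ for the flat metric. The holomorphic field $b=\xi-\xi'$ is parallel, of length $r(x')>0$. The function $g=\langle\xi',b\rangle/|b|^2$ is holomorphic near $x'$ and $b(g)=1$. The flow of $b$ therefore identifies $U$ near $x'$, holomorphically and isometrically, with $\C\times\{g=0\}$. The second factor is normal and carries a flat weak Kähler metric. By induction on the dimension, we obtain a flat Kähler cone. Its angles are less than $2\pi$ because $\om$ dominates a smooth metric.
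\end{proof}

Together with Theorem \ref{thm:current}, this proves the converse in the Main Theorem.

\section{Proof of the Main Theorem}

It remains to prove (ii) and (iii). A \emph{projective orbifold} is a connected smooth proper Deligne--Mumford stack with trivial generic stabilizer and projective coarse space. The weighted projective orbifold $\cP(a_0,\dots,a_m)$ is $[(\C^{m+1}\setminus0)/\C^*]$ for the given coprime weights; it is simply connected. A space with quotient singularities is given the orbifold structure whose charts are étale in codimension one. For a vector bundle on a curve, $\mu_{\min}$ denotes the smallest slope of a quotient.

The proof rests on two lemmas, which we prove afterwards. The first absorbs the singularities of the metric.

\begin{lemm}\label{lem:nef}
Let $\cY$ be a projective orbifold, $\theta$ a closed $(1,1)$-current with locally bounded potentials $\phi$, and $\|\cdot\|$ a Hermitian metric on $T^*\cY$ over a dense Zariski open set. Assume that in every chart $U\subset\C^m$:
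\begin{enumerate}[label=$\alph*.$,leftmargin=*]
\item $\psi(z,\sigma)=\log\|\sigma\|_z-\phi(z)$ extends to a psh function on $U\times\C^m$;
\item for each $\sigma\ne0$, all Lelong numbers of $\psi(\cdot,\sigma)$ are less than $1$.
\end{enumerate}
Then for every morphism $f:B\to\cY$ from a smooth projective curve, there is $\nu\in[0,1)$ such that
\[(1-\nu)\,\mu_{\min}(f^*T\cY)\ge\deg f^*[\theta].\]
\end{lemm}

In particular $T\cY$ is nef if $\theta=0$. If $[\theta]$ has degree at least $\varepsilon\deg H$ on every curve, with $H$ ample and $\varepsilon>0$, then $f^*T\cY$ is ample for all nonconstant $f$. In that case $-K_\cY-m\varepsilon H$ is nef, so $-K_\cY$ is ample too.

For the second lemma, give $\cP(1,\ell)$ coordinates $[s:t]$ of weights $1,\ell$, and mark the point $0=[0:1]$. A \emph{teardrop} is a nonconstant representable morphism $f:\cP(1,\ell)\to\cY$, for some $\ell\ge1$. Its \emph{foot} is the point $p=f(0)$, together with the induced embedding of $\bmu_\ell$ in the stabilizer of $p$, up to conjugacy. When $-K_\cY$ is ample, a teardrop is \emph{minimal} if its anticanonical degree is the least among all teardrops.

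\begin{lemm}\label{lem:mori}
Let $\cY$ be a projective orbifold of positive dimension with $-K_\cY$ ample and $T\cY$ nef.
\begin{enumerate}[label=$\alph*.$,leftmargin=*]
\item Teardrops exist, and the minimal ones form a smooth proper Deligne--Mumford stack.
\item Let $\cV$ be a connected component of this stack, and fix a foot which occurs in $\cV$. If $f^*T\cY$ is ample for all $f\in\cV$ with that foot, then $\cY$ has a finite étale cover by a weighted projective orbifold.
\end{enumerate}
\end{lemm}

This is Mori's argument \cite{Mor}. Its adaptation to orbifolds is due to Li and Zhou \cite{LZ}; see also \cite{HS} for the Sasakian version of Frankel's conjecture. We include a proof because we need to assume ampleness for one foot only.

The two lemmas give at once a Frankel theorem in which the curvature need not be constant. It applies in particular to conic metrics along normal crossing divisors.

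\begin{theo}\label{thm:frankel}
Let $\cY$ be a projective orbifold with a current $\om$ which is a weak Kähler metric in each chart. If the bisectional curvature of $\om$ has a positive lower bound on its smooth locus, then $\cY$ has a finite étale cover by a weighted projective orbifold.
\end{theo}

\begin{proof}
Take $\|\cdot\|=|\cdot|_\om$ and $\theta=c\,\om$ with $c>0$ small. The curvature bound makes $\psi$ psh over the smooth locus. Lemma \ref{lem:lelong} shows that $\psi$ is locally bounded above, so that it extends, and that its Lelong numbers are less than $1$. Since $\om$ has bounded potentials and dominates a Kähler form, its degree on curves dominates a multiple of an ample class. Apply Lemmas \ref{lem:nef} and \ref{lem:mori}.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
We show by induction on $n$ that a flat Kähler cone $C$ with angles less than $2\pi$ is the quotient of $\C^n$ by a finite group acting freely in codimension one. This is clear for $n=1$.

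For $n\ge2$, the induction hypothesis makes $C\setminus\{o\}$ an orbifold $\mathcal C$. By Proposition \ref{prop:weak}, $\om$ is a weak Kähler metric in its charts. The quotient $\cY=[\mathcal C/\C^*]$ by the action of Proposition \ref{prop:affine} is a projective orbifold, whose charts are slices transverse to the orbits.

A covector $\sigma$ on $\cY$ pulls back to an invariant covector field along an orbit. Over $C^\circ$, decompose it as $\sum\sigma_j$ according to the eigenvalues $\lambda_j$ of $\Lambda$, and set
\[\|\sigma\|^2=\sum_jN^{2\lambda_j}|\sigma_j|^2_\om .\]
This is constant along the orbit, so it defines a metric on $T^*\cY$ over a Zariski open set. Take $\phi=\lambda\log N$ on the slices, where $\lambda=\min\lambda_j>0$. Then
\[\psi=\tfrac12\log\sum_jN^{2(\lambda_j-\lambda)}|\sigma_j|_\om^2\]
is psh, because $\log N$ is psh and the eigenbundles are unitary flat.

In a chart of $\mathcal C$ which is the product of a slice with a disc, $\psi$ differs from $\log|\sigma|_\om$ by a bounded function. So Lemma \ref{lem:lelong} gives both hypotheses of Lemma \ref{lem:nef}. The class $[\theta]$ is ample by Proposition \ref{prop:affine}. Lemma \ref{lem:mori} now provides a finite étale cover $\cP\to\cY$ by a weighted projective orbifold.

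The $\C^*$-bundle $\mathcal C\to\cY$ pulls back to the complement of the zero section in $\O_\cP(-e)$ for some $e>0$, and this is finitely covered by $\C^n\setminus0$. Hence $\C^n\setminus0$ is the universal cover of $\mathcal C$. Its deck group $G$ is finite and acts freely in codimension one. The action extends to $\C^n$ by Hartogs' theorem, and $C=\C^n/G$ by normality. This completes the induction.

In an orbifold chart of $X$, the equation $\Ric\om=(n+1)\kappa\,\om+[\Delta]$ holds outside codimension two, by the explicit model. It holds everywhere because pluriharmonic functions extend across such sets. The potential is bounded and the volume is locally finite, so the adapted measure of $(X,\Delta)$ is locally finite. This means that the pair is klt.

Finally, $\om$ has continuous strictly psh potentials, so its class is Kähler by \cite{Var}. If $X$ is compact and $\kappa\ne0$, this class is a multiple of the $\R$-Cartier class $K_X+\Delta$. A nearby rational class is then Kähler, and $X$ is projective.
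\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Let $\cX$ be the orbifold associated with $X$. It suffices to find a finite étale cover of $\cX$ by a weighted projective orbifold, since this will be its universal cover. For $\kappa=1$, apply Theorem \ref{thm:frankel}. We assume from now on that $\kappa=0$.

\smallskip
\emph{Reduction to a simply connected Fano orbifold.} The holonomy around a component of $\Delta$ is a nontrivial complex reflection. Its root lies in the kernel of every parallel $(2,0)$-form. By irreducibility, such forms vanish and the parallel $(1,1)$-forms are the multiples of $\om$. Theorem \ref{thm:cheeger} gives $b_2(X)=1$. So $c_1(\cX)=[\Delta]$ is a positive multiple of a Kähler class, and $-K_\cX$ is ample. So far we have used only that $\Delta\neq0$ and that the full holonomy group is irreducible.

By the orbifold versions of the theorems of Yau and Myers, $\pi_1(\cX)$ is finite. The holonomy of the universal cover still contains the reflections. We may therefore assume that $X_{\rm reg}$ is simply connected. Lemmas \ref{lem:lelong} and \ref{lem:nef}, with $\theta=0$, show that $T\cX$ is nef. Hence, for a teardrop $f$, the bundle $f^*T\cX$ is a sum of line bundles of nonnegative degrees. It is ample exactly when $H^0(f^*T^*\cX)=0$.

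\smallskip
\emph{Parallel forms along teardrops.} Let $\mathscr P$ be the sheaf on $\cX$ of holomorphic $1$-forms which are parallel on $X^\circ$. By Proposition \ref{prop:weak}, a chart is a flat Kähler cone near each of its points. Linearizing the torus $T$ of Proposition \ref{prop:affine} at such a point gives coordinates $z_j$ which are homogeneous, say of degrees $w_j$. As $|dz_j|$ is bounded, $w_j\ge1$. If $w_j>1$, then $|dz_j|\to0$ at the apex. If $w_j=1$, then $|dz_j|^2$ is psh and invariant under dilations, hence constant, and $dz_j$ is parallel.

Thus the Hermitian form extends continuously, as a semidefinite form, to all of $T^*\cX$. Moreover, each covector differs by a covector of norm zero from the value of a unique germ of $\mathscr P$.

Let $f$ be a teardrop and $\sigma\in H^0(f^*T^*\cX)$. The function $|\sigma|^2$ is subharmonic, hence constant. Let $\tau$ be the germ of $\mathscr P$ attached to $\sigma(t_0)$. The function $t\mapsto\langle\sigma(t),\tau\rangle$ is holomorphic near $t_0$, is bounded by $|\tau|^2$, and equals $|\tau|^2$ at $t_0$. So it is constant, and $|\sigma(t)-\tau|=0$ near $t_0$.

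The germs attached to $\sigma$ therefore form a section of $f^{-1}\mathscr P$. It is nonzero if $|\sigma|\neq0$, and it induces $\sigma$ if $f$ meets $X^\circ$. By compactness of the curve, a section of $f^{-1}\mathscr P$ extends to all small deformations of $f$.

\smallskip
\emph{Teardrops meeting $X^\circ$.} Let $\cV$ be a connected component of the stack of minimal teardrops, and $\mathrm{ev}:\mathcal U\to\cX$ its universal curve. Since $T\cX$ is nef, $\mathrm{ev}$ is a submersion except possibly at the marked points when $\ell>1$, and these lie over $X_{\rm sing}$. Over the simply connected manifold $X_{\rm reg}$, it is thus a proper submersion with connected total space. Hence its fibers there are connected.

For $(f,t)$ over $X^\circ$, consider the space of values at $t$ of $H^0(f^*T^*\cX)$. These sections extend to nearby curves as parallel forms, and $h^0$ is upper semicontinuous. So these spaces form a parallel subbundle of $\mathrm{ev}^*T^*X^\circ$. It is constant on the fibers of $\mathrm{ev}$, and descends to a parallel subbundle of $T^*X^\circ$. It is not all of $T^*X^\circ$, because $df\ne0$ forces $f^*T\cX$ to have a summand of positive degree. By irreducibility it is zero. Thus $H^0(f^*T^*\cX)=0$ for all $f\in\cV$ meeting $X^\circ$, and these are dense in $\cV$.

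\smallskip
\emph{The choice of a foot.} Take a foot occurring in $\cV$, and let $Z$ be the fixed locus of $\bmu_\ell$ in a chart around it. As $T\cX$ is nef, the invariant tangent vectors at the marked point extend to sections of $f^*T\cX$. So all nearby points of $Z$ occur as feet. By $(*)$, we can choose one of them, $p$, near which $Z$ lies in the Euclidean factor $\C^k\times\{o\}$ of a local model of the chart.

Suppose that $f\in\cV$ has this foot and that $0\ne\sigma\in H^0(f^*T^*\cX)$. By nefness, $\sigma$ vanishes nowhere. The covector $\sigma(0)$ is $\bmu_\ell$-invariant, so it is nonzero on $T_pZ$, hence on $\C^k$. Therefore $|\sigma|\ne0$. We obtain a nonzero parallel form along $f$, and thus along nearby members of $\cV$ which meet $X^\circ$. This is a contradiction. So Lemma \ref{lem:mori} applies to this foot.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem \ref{thm:cheeger} there is a nonzero parallel skew endomorphism. Its square is scalar by irreducibility, so a multiple of it is a complex structure. By Lemma \ref{lem:real}, $X$ is a flat Kähler cone manifold, and it has quotient singularities by (ii).

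The set $X_{\rm sing}$ is a subcomplex of real codimension at least four in a PL manifold. Its complement in the open star of any point is therefore simply connected, so the local groups are trivial and $X$ is a complex manifold.

We have $\Delta\ne0$, for otherwise $X$ would be a closed flat manifold, and these have reducible holonomy in dimension at least two \cite{HSz}. The beginning of the proof of (iii) shows that $X$ is Fano, hence simply connected. So the loops around the $D_k$ generate the whole holonomy group. Then (iii) shows that $X$ is a smooth weighted projective space, that is, $\P^n$.
\end{proof}

We now prove the two lemmas. The rescaling in the first proof is the usual construction of a tangent current, and the loss of positivity is of the same kind as in Demailly's regularization theorem \cite{Dem}.

\begin{proof}[Proof of Lemma \ref{lem:nef}]
Put $E=f^*T\cY$ and $\mu_{\min}=\mu_{\min}(E)$. Let $Q$ be a semistable quotient bundle of $E$ of slope $\mu_{\min}$, so that $Q^*\subset E^*$. Cover $B$ by finitely many discs $B_i'\Subset B_i$ such that, near $\overline B_i$, the map $f$ lifts to a map $f_i$ into a chart. For $t\in B_i$, $\sigma\in Q_t^*$ and small $v\in E_t$, set
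\[u_i(t,\sigma,v)=\psi_i(f_i(t)+v,\sigma).\]
This is a psh function.

We compare two charts. The point $f_i(t)+v$ corresponds to $f_j(t)+v'$, where $v'=v+O(|v|^2)$ in $E_t$. At this point, the constant extensions of $\sigma$ in the two charts differ by a covector of Euclidean length $O(|\sigma||v|)$. By $a$, its norm $\|\cdot\|$ is also $O(|\sigma||v|)$. The function $\phi_i-\phi_j$ is pluriharmonic; let $h_{ij}$ be its pullback to $B$. Then, almost everywhere and with locally uniform constants,
\begin{equation}\label{eq:trans}
e^{u_j(t,\sigma,v')}=e^{u_i(t,\sigma,v)+h_{ij}(t)}+O(|\sigma||v|).
\end{equation}

For small $\delta>0$, let
\[c(\delta)=\max_i\,\sup\{u_i(t,\sigma,v):t\in\overline{B_i'},\ |\sigma|\le1,\ |v|\le\delta\}.\]
This is a convex nondecreasing function of $\log\delta$. Its slope $\nu$ at $-\infty$ is at most a Lelong number of some $\psi_i(\cdot,\sigma)$ with $\sigma\neq0$. So $0\le\nu<1$ by $b$. As $\delta\to0$, we get
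\begin{equation}\label{eq:slope}
c(R\delta)-c(\delta)\to\nu\log R\quad\text{for all }R>0,\qquad\delta e^{-c(\delta)}\to0.
\end{equation}

Consider the psh functions $u_i(t,\sigma,\delta v)-c(\delta)$. By \eqref{eq:trans} and \eqref{eq:slope}, they are locally uniformly bounded above on $(Q^*\oplus E)|_{B_i}$. Along a subsequence, each converges in $L^1_{\rm loc}$ to a psh function $w_i$, or locally uniformly to $w_i\equiv-\infty$. The second limit in \eqref{eq:slope} removes the error term in \eqref{eq:trans}, so
\[w_j=w_i+h_{ij}.\]
The definition of $c$ prevents all the $w_i$ from being identically $-\infty$. As $B$ is connected, none is.

The first limit in \eqref{eq:slope} gives $w_i\le\log|\sigma|+\nu\log|v|$ over $B_i'$. A subharmonic function on $\C^*$ which is bounded above is constant. Hence $w_i$ is logarithmically homogeneous, of degree $1$ in $\sigma$ and of degree $\nu$ in $v$.

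Fix $\varepsilon>0$ and an area form $\varrho$ of mass one on $B$, and let $d=\deg f^*[\theta]$. Choose smooth functions $\chi_i$ with $\chi_i-\chi_j=h_{ij}$ and $\ddc\chi_i=d\,\varrho$. Choose smooth Hermitian metrics on $E$ and $Q^*$ whose curvatures are at least $(\mu_{\min}-\varepsilon)\varrho$ and $(-\mu_{\min}-\varepsilon)\varrho$ respectively. These exist: apply the Narasimhan--Seshadri theorem to the graded pieces of a filtration with stable quotients, and scale down the extension classes.

Using these norms, $w_i+\chi_i-\log|\sigma|-\nu\log|v|$ is an upper semicontinuous function on the fiber product of the bundles of lines in $Q^*$ and $E$. It attains a finite maximum, at $(t_0,\sigma_0,v_0)$ say. Extend $\sigma_0$ and $v_0$ to local holomorphic sections whose covariant derivatives vanish at $t_0$. Up to a constant, the smooth function $\log|\sigma(t)|+\nu\log|v(t)|-\chi_i(t)$ touches the subharmonic function $w_i(t,\sigma(t),v(t))$ from above at $t_0$. Its Laplacian there is thus nonnegative, which gives
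\[(\mu_{\min}+\varepsilon)-\nu(\mu_{\min}-\varepsilon)-d\ge0.\]
Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mori}]
Let $m=\dim\cY$, write $T=T\cY$, and embed the coarse space $Y$ in a projective space by a multiple of $-K_\cY$. We use the theorem of Abramovich and Vistoli \cite[Theorem 1.4.1]{AV}. For a tame target, twisted stable maps of fixed genus, degree and number of markings form a proper stack, quasi-finite over the stack of stable maps to $Y$. Their domains have stabilizers only at nodes and markings.

On $\cP(1,\ell)$, vector bundles split as sums of the bundles $\O(b)$ \cite{MT}. The bundle $\O(b)$ has degree $b/\ell$ and Euler characteristic $\lfloor b/\ell\rfloor+1$, and $H^1(\O(b))=0$ for $b\ge-\ell$. The ideal of $0$ is $\O(-1)$, and the ideal of $\infty=[1:0]$ is $\O(-\ell)$.

\smallskip
$a.$ Assume first that teardrops exist, and consider a twisted stable map of genus zero, with one marking, of the minimal degree. If its domain is reducible, it has at least two end components. Both are nonconstant by stability. One of them is unmarked, and is then a teardrop of smaller degree. This is impossible, so the minimal teardrops form a proper stack. It is smooth because nefness gives $H^1(f^*T)=0$. Next we claim:
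\begin{equation}\label{eq:finite}
\text{for $p\ne q$ in $Y$, only finitely many minimal teardrops have $f(0)=p$, $f(\infty)=q$,}
\end{equation}
up to reparametrization. Indeed, they form a complete family. On the other hand, their coarse maps can be written as $[v_0+v_1x+\dots+v_dx^d]$, where $v_0$ and $v_d$ are fixed lifts of $p$ and $q$, uniquely up to a finite group. So the family is quasi-finite over an affine variety, and is finite.

The space of maps $\cP(1,\ell)\to\cY$ has dimension at least $\chi(f^*T)>\deg f^*T$ at $f$. Fixing two values imposes at most $2m$ conditions, and by \eqref{eq:finite} leaves a space of dimension at most one. Hence minimal teardrops satisfy $\deg f^*T\le2m+1$. This bound does not use nefness, and it holds for the reductions of $\cY$ to large positive characteristic.

In such a reduction, take a nonconstant map from a smooth projective curve $B$ to $\cY$. After composition with a high power of Frobenius, it deforms with the image of one point fixed. By the rigidity lemma, the graphs of these deformations degenerate to a twisted stable map into $B\times\cY$ with rational trees attached to $B$. An end component of such a tree is a teardrop. So all these reductions have teardrops of bounded degree. The stacks of twisted stable maps are of finite type over the base, and it follows that $\cY$ has a teardrop.

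\smallskip
$b.$ For $m=1$, this is the classification of orbifold curves of positive Euler characteristic. Let $m\ge2$. Choose a linear chart at the foot $p$ in which $\bmu_\ell$ acts with weights $a_1,\dots,a_m\in\{1,\dots,\ell\}$.

Consider the parametrized teardrops in $\cV$ with this foot, each equipped with an equivariant lift $\hat f:(\C,0)\to(\C^m,0)$ of its germ at $0$. Let $M$ be a connected component of this space. It is a manifold with tangent space $H^0(f^*T(-1))$. The group of reparametrizations
\[(s,t)\longmapsto(\lambda s,\,t+cs^\ell),\qquad\lambda\in\C^*,\ c\in\C,\]
acts on $M$. By $a$, the action is proper with compact quotient.

We use two maps defined on $M$. The first is the evaluation $f\mapsto f(\infty)$. The second is $\gamma=(\gamma_i):M\to\C^m$, where
\[\hat f_i(s)=\gamma_is^{a_i}+O(s^{a_i+\ell}).\]
The cokernels of their differentials inject into $H^1(f^*T(-1-\ell))$, which vanishes since $f^*T$ is ample. So both are submersions. By \eqref{eq:finite}, the general fibers of the first have dimension one. Hence $\dim M=m+1$ and $h^0(f^*T(-1-\ell))=1$. In particular, every summand $\O(b)$ of $f^*T$ has $b\le2\ell$.

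The action of the subgroup $\C$ gives a nonzero section of $f^*T$, which near $0$ is a multiple of $s^{\ell+1}\partial_s\hat f$. If $\gamma(f)=0$, this section would vanish to order greater than $2\ell$, which is impossible. So $\gamma$ omits $0$.

The subgroup $\C$ acts properly, hence freely, and preserves $\gamma$. We obtain a local biholomorphism $M/\C\to\C^m\setminus0$. It is $\C^*$-equivariant for the positive weights $a_i$, and the source is compact modulo $\C^*$, so it is proper. As $\C^m\setminus0$ is simply connected, it is an isomorphism.

The equivariant principal $\C$-bundle $M\to\C^m\setminus0$ is classified by an element of $H^1(\cP(a_1,\dots,a_m),\O(\ell))=0$. So it has an equivariant section $v\mapsto f_v$, with $f_{\lambda\cdot v}(s,t)=f_v(\lambda s,t)$. This identifies $M$ with $(\C^m\setminus0)\times\C$, with weights $a_1,\dots,a_m,\ell$. The evaluation becomes an étale map
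\[\cP(a_1,\dots,a_m,\ell)\setminus\{[0:\dots:0:1]\}\longrightarrow\cY,\qquad[v:c]\longmapsto f_v([1:c]).\]
In the chart $c=1$ and for small $v$, it lifts to $v\mapsto\hat f_v(1)$, which tends to $0$ with $v$. So it extends over the missing point. Its Jacobian cannot have an isolated zero since $m\geq2$, so the extension is étale. It is the required finite cover.
\end{proof}

\section{The example of reflection groups}\label{sec:ex}

Let $\Gamma$ be a discrete group of holomorphic isometries of $\C^n$ generated by complex reflections, and let $X=\C^n/\Gamma$. The Euclidean metric descends to a flat weak Kähler metric on $X$. So $X$ is a Kähler cone manifold, with angle $2\pi/k$ along the image of a mirror of order $k$.

Remove from $\C^n$ the fixed spaces of codimension at least two. What remains is simply connected, and $\Gamma$ is generated by elements with fixed points in it. Its quotient is therefore simply connected, and so is $X_{\rm reg}$.

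If $\Gamma$ is finite, the proof of (ii) gives $X\simeq\C^n$. This is the theorem of Chevalley, Shephard and Todd. One may thus read (ii) as an extension of that theorem to cones whose holonomy is not discrete.

If $\Gamma$ is cocompact with irreducible linear part, then (iii) shows that $X$ is a weighted projective space. This is the conjecture of Bernstein and Schwarzman. It goes back to Looijenga \cite{Loo} for groups coming from root systems, and was proved in general by Rains \cite{Rai} through the classification.

\medskip

Finally, the bound on the angles cannot be dropped in (ii) and (iii). For integers $d_i\ge2$, consider
\[C=\Big\{\sum_{i=0}^nz_i^{d_i}=0\Big\}\longrightarrow\Big\{\sum_{i=0}^nw_i=0\Big\}\simeq\C^n,\qquad w_i=z_i^{d_i}.\]
This map is finite and branched over $n+1$ hyperplanes. Pulling back the Euclidean metric makes $C$ a flat Kähler cone with angles $2\pi d_i$. For $n=3$ and all $d_i=2$, it is the ordinary double point, which is not a quotient singularity. In the same way, the pullback of the Fubini--Study metric makes every Fermat hypersurface a Kähler cone manifold of curvature $1$.

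\end{document}
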